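\documentclass[11pt]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wh}{\widehat}

\title{Nonuniqueness in the Inverse Conductivity Problem\\with One Measurement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The inverse conductivity problem with one measurement asks whether one boundary current and the resulting voltage determine an inclusion of known conductivity. Earlier work proved uniqueness for disks, for convex polygons, and locally among smooth domains. We prove that uniqueness fails for simply connected inclusions in the plane. For every body, every contrast and every nonzero current, two distinct Jordan domains with analytic boundaries produce the same voltage. We start from two domains with holes whose outer boundaries cross, and slit each of them inside the other. A comparison of harmonic primitives shows that the opening of a slit can be compensated exactly by moving the outer boundary of the other domain. The same construction gives a negative answer to the exterior inverse problem of potential theory in every dimension. Two distinct topological balls can have equal Newtonian potentials everywhere outside their union. It also gives two distinct univalent polynomials with the same moments.
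\end{abstract}

\section{Introduction and main result}\label{sec:intro}

Impedance imaging asks what can be learned about a conductor from currents and voltages on its boundary. Let \(\Omega\subset\C\) be a bounded Lipschitz domain of conductivity one. Suppose that it contains an inclusion \(D\Subset\Omega\) of known conductivity \(k>0\). A current \(J\in H^{-1/2}(\partial\Omega)\) of mean zero produces a voltage \(u\in H^1(\Omega)\), unique up to a constant, with
\begin{equation}\label{eq:cond}
 \operatorname{div}\bigl((1+(k-1)\one_D)\nabla u\bigr)=0\quad\text{in }\Omega
\end{equation}
and \(\partial_Nu=J\) on \(\partial\Omega\). Here \(\one_D\) is the indicator function and \(N\) is the outer unit normal. The \emph{problem with one measurement} asks whether the single pair \((J,u|_{\partial\Omega})\) determines \(D\).

If \(k=1\) or \(J=0\), the voltage does not depend on \(D\). Inclusions with holes must also be excluded. If \(\Omega\) is a disk and \(J=\cos\theta\), a concentric annulus gives the same voltage as a suitable concentric disk. The question therefore concerns simply connected inclusions, with \(k\ne1\) and \(J\ne0\).

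In 1988, Isakov proved that the set of all measurements determines the inclusion \cite{Isakov}. In 1989, Friedman and Isakov showed that one measurement determines a convex polyhedron lying far enough from \(\partial\Omega\) \cite{FI}. Barcel\'o, Fabes and Seo removed the distance condition in 1994 by choosing a special current \cite{BFS}. In 1996, Kang and Seo treated disks \cite{KS}, and Seo treated general polygons with two measurements \cite{Seo}. Liu and Tsou proved stability for convex polygons in 2020 \cite{LT}.

Less is known for general shapes. Cherednichenko \cite{Cher} and Alessandrini, Isakov and Powell \cite{AIP} obtained local uniqueness in the plane, for suitable boundary data, from a Riemann--Hilbert problem. Alessandrini and Isakov showed that a failure of uniqueness forces parts of the boundaries to be analytic \cite{AI}. Kang and Seo gave examples of nonuniqueness in which \(k\) is also unknown \cite{KS2}. To our knowledge, global uniqueness for smooth simply connected inclusions with known \(k\) has remained open.

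An older question is closely related. A bounded domain in \(\R^d\) is \emph{solid} if it is the interior of its closure and the complement of that closure is connected. The exterior inverse problem of potential theory asks whether two solid domains coincide if their Newtonian potentials agree outside their union. Novikov proved this in 1938 for domains that are starlike about a common point \cite{Novikov}. It also holds if the intersection is convex \cite{Shah} or if one domain is convex \cite{GS}. Gardiner and Sj\"odin record the general question as a long-standing open problem \cite{GS}. In 1978, Sakai used disks and annuli to build two Jordan domains with the same moments \cite{Sakai}. Equal moments give equal potentials near infinity, but give no information on bounded components of the complement of the union.

Our construction has features in common with the recent work of Ji, Wang and Yu on the Belgian chocolate problem \cite{JWY}. They build a function with real symmetry from the conformal map onto a slit domain, and they dilate it to obtain regular solutions. Their key step compares the harmonic primitives of two holomorphic functions whose boundary values lie on a common graph \cite[Lemma~4.1]{JWY}. We use a linear form of that comparison in one lemma on the outer boundary of an inclusion (Section~\ref{sec:outer}), and a similar dilation appears when we open slits (Section~\ref{sec:slits}). We obtain a negative answer for both inverse problems. The potential problem is treated in Section~\ref{sec:potential}. For conductivities the result is as follows.

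\begin{theorem}[Nonuniqueness with one measurement]\label{th:main}
Let \(\Omega\subset\C\) be a bounded Lipschitz domain, let \(k>0\) with \(k\neq1\), and let \(J\neq0\) be a current of mean zero. There are two distinct Jordan domains \(D_1,D_2\Subset\Omega\) with analytic boundaries whose voltages, suitably normalized, agree in a neighborhood of \(\partial\Omega\). The same holds if a nonconstant boundary voltage in \(H^{1/2}(\partial\Omega)\) is prescribed in place of \(J\).
\end{theorem}

Thus no choice of the single measurement restores uniqueness. The two inclusions are not convex, and the theorem does not decide the problem within the class of convex inclusions.

\section{The matching problem in the plane}\label{sec:match}

Write \(\D\) for the open unit disk and \(\T\) for its boundary. A set is \emph{symmetric} if it is invariant under conjugation. A function \(f\) is symmetric if \(f(\bar z)=\overline{f(z)}\). An \emph{analytic domain} is a bounded domain \(D\) whose boundary consists of finitely many disjoint analytic Jordan curves. Let \(\wh D\) be the Jordan domain enclosed by the outer curve. The components of \(\wh D\setminus D\) are the \emph{holes} of \(D\).

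Fix \(-1<\nu<1\). A \emph{configuration} \((D,C)\) consists of a symmetric analytic domain and a continuous symmetric function \(C:\C\to\C\) with the following properties, where \(F=z-\nu C\).
\begin{enumerate}
\item[(i)] \(C\) is holomorphic off \(\overline D\) and vanishes at infinity.
\item[(ii)] \(Q=C-\overline F\) is holomorphic in \(D\).
\item[(iii)] The restrictions of \(C\) to \(D\) and to \(\C\setminus\overline D\) extend real-analytically across \(\partial D\). The corresponding extensions of \(F\) have positive Jacobian on \(\overline D\) and on \(\C\setminus D\), respectively.
\end{enumerate}
The map \(F\) is a proper local homeomorphism, hence a homeomorphism of the plane. In \(D\) we have
\begin{equation}\label{eq:ident}
 g:=F+\nu\overline F=z-\nu Q,\qquad
 (1-\nu^2)\overline F=\bar g-\nu g,\qquad
 C+\nu\overline C=\bar z+Q .
\end{equation}
Thus \(g\) and \(Q\) are holomorphic near \(\overline D\), the derivative \(g'\) has no zeros there, and \(C\) is harmonic in \(D\). For example, the disk of radius \(R\) about \(0\) carries the configuration with \(C=\bar z\) inside and \(C=R^2/z\) outside.

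Put \(k=(1+\nu)/(1-\nu)\) and \(F=u+iv\). Then \(u+iv\) is holomorphic off \(\overline D\), and \(u+iv/k=g/(1+\nu)\) is holomorphic in \(D\). Hence \((1+(k-1)\one_D)\nabla u=(v_y,-v_x)\), and \(u\) is a weak solution of \eqref{eq:cond} in the whole plane. For \(\nu=0\) we have \(\bar\partial C=\one_D\), so \(C\) is the Cauchy transform \(\pi^{-1}\int_D(z-\zeta)^{-1}\,dA(\zeta)\).

The \emph{exterior function} \(c\) is the holomorphic continuation of \(C\) from the outside of the outer curve to a neighborhood of \(\C\setminus\wh D\). Two configurations are \emph{matched} if their exterior functions coincide in a neighborhood of \(\C\setminus(\wh D_1\cup\wh D_2)\).

\begin{theorem}[Matched Jordan domains]\label{th:match}
For every \(\nu\in(-1,1)\) there are two matched configurations whose domains are distinct Jordan domains containing the origin.
\end{theorem}

Section~\ref{sec:outer} shows that every small symmetric change of an exterior function is realized by a nearby configuration. Section~\ref{sec:slits} constructs a matched pair with holes and then opens the holes of one domain at a time. Section~\ref{sec:body} transfers the result to a bounded conductor.

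\section{Boundary comparison and the outer curve}\label{sec:outer}

\subsection{The harmonic primitive}

Fix \(0<\alpha<1\). Let \(\mathcal A\) be the real Banach space of symmetric functions in \(C^{1,\alpha}(\overline\D)\) that are holomorphic in \(\D\). The uniqueness argument below is that of \cite[Lemma~4.1]{JWY}, applied to lines that vary with the boundary point. The lemma also follows from the classical index theory of the Riemann--Hilbert problem, which is the tool used for the linearized inverse problem in \cite{Cher,AIP}.

\begin{lemma}[Linear boundary problem]\label{lem:linear}
Let \(m\) be a smooth symmetric function on \(\T\) without zeros and with winding number \(-1\). For each symmetric \(b\in C^{1,\alpha}(\T)\), the equation \(m\delta-q=b\) has exactly one solution with \(q\in\mathcal A\) and with \(\delta\in C^{1,\alpha}(\T)\) real and symmetric.
\end{lemma}

\begin{proof}
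Write \(\zeta=re^{i\theta}\). After changing the signs of \(m\) and \(\delta\), assume that \(m(1)>0\). Then \(\zeta m\) has a continuous argument on \(\T\) that is odd in \(\theta\). Approximating it by a sine polynomial gives a real polynomial \(p\) such that \(a=\zeta me^{-p}\) has positive real part on \(\T\). Put
\[
 \beta=\frac{\im a}{\re a},\qquad W=\zeta e^{-p}q,\qquad b_1=\zeta e^{-p}b .
\]
The equation becomes \(a\delta=W+b_1\). It determines a real \(\delta\) exactly when \(W+b_1\) lies on the graph \(y=\beta(\theta)x\) at each point of \(\T\). The harmonic primitive
\[
 H(\zeta)=\im\int_0^\zeta W(s)\,\frac{ds}{s}
\]
satisfies \(rH_r=\im W\) and \(H_\theta=\re W\). The map \(q\mapsto H\) is a bijection from \(\mathcal A\) onto the harmonic functions in \(C^{2,\alpha}(\overline\D)\) that are odd in \(\theta\). The graph condition is the case \(t=1\) of
\begin{equation}\label{eq:oblique}
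 H_r-t\beta H_\theta=b_2\quad\text{on }\T,\qquad 0\le t\le1,
\end{equation}
with \(b_2=\beta\re b_1-\im b_1\). Both \(\beta\) and \(b_2\) are odd.

Compare two odd harmonic solutions of \eqref{eq:oblique}. At a boundary point where their difference is smallest, the tangential derivatives agree. By \eqref{eq:oblique}, the radial derivatives agree too. Hopf's lemma shows that the difference is constant, and oddness makes it zero.

The Schauder estimate for oblique derivatives \cite[Theorem~6.30]{GT} bounds \(\|H\|_{2,\alpha}\) by a multiple of \(\|H\|_\infty+\|b_2\|_{1,\alpha}\), uniformly in \(t\). The term \(\|H\|_\infty\) can be dropped. Otherwise compactness would give a nonzero odd solution with \(b_2=0\) for some \(t\). At \(t=0\) we have the Neumann problem, which is solvable because odd data have mean zero. The method of continuity gives solvability at \(t=1\).
\end{proof}

\subsection{Realizing a nearby exterior function}

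\begin{proposition}\label{pr:move}
Let \((D,C)\) be a configuration with exterior function \(c\). Let \(c_n\) be symmetric holomorphic functions that vanish at infinity and converge uniformly to \(c\) on a fixed neighborhood of \(\C\setminus\wh D\). For large \(n\) there is a configuration with exterior function \(c_n\), and its boundary curves converge in \(C^1\) to those of \(D\).
\end{proposition}

\begin{proof}
Let \(\Gamma=\partial\wh D\), and let \(\phi_0:\D\to\wh D\) be a symmetric conformal map. Let \(C^0\) be the restriction of \(C\) to \(\wh D\), continued real-analytically across \(\Gamma\), and put \(F^0=z-\nu C^0\). We seek \(\phi,q\in\mathcal A\) with \(\phi(0)=\phi_0(0)\) and
\begin{equation}\label{eq:free}
 c_n(\phi+\nu q)-C^0(\phi)-q=0\quad\text{on }\T .
\end{equation}
Near \((\phi_0,0)\), the left side is a continuously differentiable map into the symmetric functions in \(C^{1,\alpha}(\T)\). These maps and their derivatives converge uniformly to the corresponding map with \(c\) in place of \(c_n\). The limit map vanishes at \((\phi_0,0)\).

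\medskip
\noindent\textit{The derivative is invertible.}
Put \(f=z-\nu c\), and let \(M=\partial_N(c-C^0)\) on \(\Gamma\). Since \(c-C^0\) vanishes on \(\Gamma\), the derivative of the limit map is
\[
 (\dot\phi,\dot q)\longmapsto M(\phi_0)\,\delta-f'(\phi_0)\,\dot q,
 \qquad \delta=|\phi_0'|\re\frac{\dot\phi}{\zeta\phi_0'} .
\]
By the Schwarz formula, \(\dot\phi\mapsto\delta\) is a bijection from \(\{\dot\phi\in\mathcal A:\dot\phi(0)=0\}\) onto the real symmetric functions in \(C^{1,\alpha}(\T)\).

A function that vanishes on \(\Gamma\) satisfies \(\bar\partial=\frac12N\partial_N\) there, with \(N\) regarded as a complex number. By \eqref{eq:ident}, we have \(\bar\partial(C^0+\nu\overline{C^0})=1\), while \(\bar\partial(c+\nu\bar c)=\nu\overline{c'}\). Subtraction gives
\[
 M+\nu\overline M=-2\,\overline{Nf'} .
\]
The function \(f'\) has no zeros outside \(\wh D\) and tends to \(1\) at infinity, so its winding number on \(\Gamma\) is zero. The right side therefore has no zeros and has winding number \(-1\). The homotopy \(M+t\nu\overline M\), \(0\le t\le 1\), shows that the same holds for \(M\). Lemma~\ref{lem:linear}, with \(m=(M/f')\circ\phi_0\), proves invertibility. The inverse function theorem gives solutions \((\phi_n,q_n)\to(\phi_0,0)\) of \eqref{eq:free}.

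\medskip
\noindent\textit{The solutions are analytic.}
Substitute \(C^0=Q+(\bar g-\nu g)/(1-\nu^2)\) in \eqref{eq:free}. This gives \(\overline{g\circ\phi_n}=\Psi\) on \(\T\), where \(\Psi\) is holomorphic on the inner side of \(\T\) and continuous up to \(\T\). Hence \(\overline{\Psi(1/\bar\zeta)}\) continues \(g\circ\phi_n\) across \(\T\). Since \(g'\ne0\), the map \(\phi_n\) continues as well. Since \(1-\nu c_n'\ne0\), equation \eqref{eq:free} locally determines \(q_n\) as a real-analytic function of \(\phi_n\). Thus \(q_n\) also continues across \(\T\).

\medskip
\noindent\textit{The new configuration.}
For large \(n\), both \(\phi_n\) and \(\psi_n=\phi_n+\nu q_n\) are conformal on \(\overline\D\). Let \(D_n\) be \(\psi_n(\D)\) with the images of the holes under \(\psi_n\circ\phi_n^{-1}\) removed. Define \(C_n=c_n\) outside \(\psi_n(\D)\), and define it inside by
\[
 C_n\circ\psi_n=C^0\circ\phi_n+q_n .
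\]
By \eqref{eq:free}, this function is continuous. It is holomorphic inside the holes. For \(F_n=z-\nu C_n\) we obtain \(F_n\circ\psi_n=F^0\circ\phi_n\). Away from the holes this gives \((C_n-\overline{F_n})\circ\psi_n=Q\circ\phi_n+q_n\). Properties (i)--(iii) follow.
\end{proof}

The proof also allows \(C^0\) to vary. Suppose that \((D^0_n,C^0_n)\) are configurations, that each \(D^0_n\) contains a fixed neighborhood of \(\Gamma\), and that \(C^0_n\to C^0\) uniformly there. These functions are harmonic, so all their derivatives converge near \(\Gamma\). We may therefore use \(C_n^0\) in \eqref{eq:free} and in the definition of \(C_n\). The outer curves still converge to \(\Gamma\) in \(C^1\). The new holes are the images, under maps tending to the identity, of the holes of \(D_n^0\) inside \(\Gamma\).

\section{The crossing pair and its slits}\label{sec:slits}

\subsection{Removing a set of small area}

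We use the measurable Riemann mapping theorem in the following form \cite[Section~5.3]{AIM}. For each bounded measurable set \(E\), the equation \(Z_{\bar w}=\nu\one_EZ_w\) has a unique solution in \(W^{1,2}_{\rm loc}\) with \(Z(w)=w+O(1/w)\) at infinity. This \emph{principal solution} is a homeomorphism. If sets \(E_n\subset E\) converge to \(E\) in area, their principal solutions converge uniformly to \(Z\).

\begin{lemma}\label{lem:remove}
Let \((D,C)\) be a configuration. Let \(G_n\Subset D\) be symmetric analytic domains such that the area of \(D\setminus G_n\) tends to zero. There are configurations \((D_n,C_n)\) and symmetric homeomorphisms \(\chi_n\) of the plane that map \(G_n\) conformally onto \(D_n\) and satisfy \(F_n\circ\chi_n=F\). Moreover, \(\chi_n\to z\) and \(C_n\to C\) uniformly on \(\C\).
\end{lemma}

\begin{proof}
Recall that an analytic curve has a Schwarz function \(S\), holomorphic near the curve and equal to \(\bar z\) on it. On the curve, \(|S'|=1\).

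For \(\nu=0\), take \(\chi_n(z)=z\) and let \(C_n\) be the Cauchy transform of \(G_n\). In \(G_n\) it equals \(\bar z+Q_n\), with \(Q_n\) holomorphic. By Morera's theorem, \(S+Q_n\) continues the outside values of \(C_n\) across \(\partial G_n\). Then \(Q_n\) continues too, which proves (iii).

Let \(\nu\ne0\). By \eqref{eq:ident}, the inverse of \(F\) is a holomorphic function of \(w+\nu\bar w\) on \(E=F(D)\). It is therefore the principal solution for \(E\). Let \(Z_n\) be the principal solution for the analytic domain \(E_n=F(G_n)\). It is symmetric by uniqueness. Put
\[
 D_n=Z_n(E_n),\qquad F_n=Z_n^{-1},\qquad C_n=(z-F_n)/\nu,\qquad \chi_n=Z_n\circ F .
\]
On \(E_n\) we have \(Z_n=Y_n(w+\nu\bar w)\), with \(Y_n\) conformal. This gives (i), (ii) and the conformality of \(\chi_n=Y_n\circ g\) on \(G_n\). The convergence assertions follow from that of \(Z_n\).

Let \(S\) be the Schwarz function of \(\partial E_n\). The map \(w+\nu S(w)\) is locally conformal near this boundary and agrees with \(w+\nu\bar w\) on it. Both maps preserve orientation, so they send the inner side of the boundary to the same side of its image. Hence \(Y_n(w+\nu S(w))\) on the inner side and \(Z_n\) on the outer side form a continuous, locally injective map. By Morera's theorem it is conformal across \(\partial E_n\). Thus \(\partial D_n\) is analytic, and both \(Y_n\) and the outside values of \(Z_n\) continue conformally. This proves (iii).
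\end{proof}

\subsection{Two outer curves that cross}

\begin{proposition}\label{pr:pair}
There are configurations \((D_1,C_1)\) and \((D_2,C_2)\) with exterior function \(1/z\) and the following properties. Each domain has one hole in the open upper half-plane and the conjugate hole. The four holes are disjoint and lie in \(\wh D_1\cap\wh D_2\). The outer curves are smooth radial graphs \(|z|=\rho_j(\theta)\), and \(\rho_1-\rho_2\) takes both signs on \((0,\pi)\).
\end{proposition}

\begin{proof}
Put \(a=(1+i)/4\). Apply Lemma~\ref{lem:remove} to the disk of radius \(2\), with
\[
 G_n=\{z:|z|<2-1/n,\ |z-a|>1/n,\ |z-\bar a|>1/n\}.
\]
We obtain configurations whose holes shrink to \(a\) and \(\bar a\), and whose functions \(C_n^0\) tend to \(\bar z\) near \(\T\). Use them in the variant of Proposition~\ref{pr:move}, with \(D=\D\) and \(c_n=1/z\). For a large \(n\), this gives \((D_1,C_1)\), with small holes near \(a,\bar a\) and outer curve \(C^1\)-close to \(\T\). Put \(D_2=-D_1\) and \(C_2(z)=-C_1(-z)\).

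Suppose that the outer curves coincide. By \eqref{eq:ident}, the functions \(Q_1\) and \(Q_2\) agree on that curve, hence on the connected set \(D_1\cap D_2\). On the boundary of a hole \(K\) of \(D_1\), we then have \(\overline{F_1}=C_1-Q_2\). The functions \(C_1,Q_2,F_1\) are holomorphic inside \(K\), so
\[
 2i\operatorname{area}F_1(K)=\oint_{\partial K}\overline{F_1}\,dF_1=0 .
\]
This is impossible. Thus \(\rho_1\ne\rho_2\). The two curves enclose equal areas, so the even function \(\rho_1-\rho_2\) takes both signs on \((0,\pi)\).
\end{proof}

\subsection{Opening the slits}

Let \(D\) have one hole in the open upper half-plane and the conjugate hole. Join the upper hole to the outer curve by a smooth simple arc that runs through \(D\) in the open upper half-plane. The union \(\Sigma\) of this closed arc, its conjugate and the two holes is a \emph{slit set}. The slit domain \(\wh D\setminus\Sigma\) is simply connected.

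\begin{proposition}\label{pr:open}
Let \((D_1,C_1)\) and \((D_2,C_2)\) be matched, and let \(\Sigma\) be a slit set for \(D_1\) with \(\Sigma\subset\wh D_2\). Put \(G=\wh D_1\setminus\Sigma\). There is a sequence of matched pairs with domains \(D_{1,n},D_{2,n}\) and the following properties. Each \(D_{1,n}\) is a Jordan domain. For large \(n\) it contains any given compact subset of \(G\) and misses any given compact set disjoint from \(\overline G\). The boundary curves of \(D_{2,n}\) converge in \(C^1\) to those of \(D_2\).
\end{proposition}

\begin{proof}
Let \(\Phi:\D\to G\) be a symmetric conformal map, and let \(r_n\) increase to \(1\). Apply Lemma~\ref{lem:remove} to \(G_n=\Phi(r_n\D)\). This gives \(\chi_n\) and configurations \((D_{1,n},C_{1,n})\) whose domains have the stated properties. We must continue their exterior functions to a fixed neighborhood of \(X=\C\setminus\wh D_2\).

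Write \(X_\eta\) for the open \(\eta\)-neighborhood of \(X\), and \(c\) for the exterior function of \((D_2,C_2)\). Choose \(\eta\) so small that \(X_{3\eta}\) misses \(\Sigma\), that \(c\) is holomorphic in \(X_{3\eta}\), and that \(c=C_1\) on \(X_{3\eta}\setminus\wh D_1\). Let \(F,g,Q\) belong to \((D_1,C_1)\). The function
\[
 g^*=(1-\nu^2)(c-Q)+\nu g
\]
is holomorphic near the compact set \(L=\overline{X_{2\eta}}\cap\overline G\). By \eqref{eq:ident}, it equals \(\bar g\) on the part of \(\partial\wh D_1\) near \(L\).

The map \(\Phi^{-1}\) continues conformally across \(\partial\wh D_1\setminus\Sigma\). Near \(\Phi^{-1}(L\cap\partial\wh D_1)\), the identity theorem gives
\begin{equation}\label{eq:reflect}
 g^*\bigl(\Phi(1/\bar\zeta)\bigr)=\overline{g(\Phi(\zeta))} .
\end{equation}
For large \(n\), the dilation \(\lambda_n(z)=\Phi(r_n^{-2}\Phi^{-1}(z))\) is holomorphic near \(L\), and it tends to the identity there. Define a function on \(X_{2\eta}\) by
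\[
 e_n=\frac{g^*\circ\lambda_n-\bar g}{1-\nu^2}\quad\text{in }G_n,
 \qquad e_n=0\quad\text{outside }G_n .
\]
If \(|\zeta|=r_n\), then \(r_n^{-2}\zeta=1/\bar\zeta\). Hence \eqref{eq:reflect} shows that \(e_n\) is continuous across \(\partial G_n\) for large \(n\). By \eqref{eq:ident}, the sum \(\overline F+e_n\) is holomorphic in \(G_n\cap X_{2\eta}\). Also \((g^*-\bar g)/(1-\nu^2)=c-C_1\) on \(L\), and \(c-C_1\) vanishes on \(X_{3\eta}\setminus G\). Thus \(e_n\to c-C_1\) uniformly on \(X_{2\eta}\).

For large \(n\), put
\[
 \tilde c_n=C_{1,n}+e_n\circ\chi_n^{-1}\quad\text{on }X_\eta .
\]
This function is continuous and symmetric, and it equals \(C_{1,n}\) outside \(D_{1,n}\). Inside \(D_{1,n}\) it equals \(Q_{1,n}+(\overline F+e_n)\circ\chi_n^{-1}\), which is holomorphic. By Morera's theorem, \(\tilde c_n\) is holomorphic in \(X_\eta\). It converges uniformly to \(c\). Proposition~\ref{pr:move}, applied to \((D_2,C_2)\), gives configurations with exterior functions \(\tilde c_n\). They are matched with \((D_{1,n},C_{1,n})\).
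\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:match}]
Start from Proposition~\ref{pr:pair}. The upper half of \(\wh D_1\cap\wh D_2\) is a Jordan domain containing both upper holes. Its boundary contains a point of \(\partial\wh D_1\) inside \(\wh D_2\) and a point of \(\partial\wh D_2\) inside \(\wh D_1\). Within this domain, join the hole of \(D_1\) to the first point and the hole of \(D_2\) to the second by disjoint smooth arcs. Let each arc avoid the other hole and be transversal to the curves at its ends. We obtain disjoint slit sets with \(\Sigma_1\subset\wh D_2\) and \(\Sigma_2\subset\wh D_1\).

Apply Proposition~\ref{pr:open} to \(\Sigma_1\). For large \(n\), the Jordan domain \(D_{1,n}\) contains a fixed neighborhood of \(\Sigma_2\). Lengthening or shortening the arcs of \(\Sigma_2\) slightly gives a slit set for \(D_{2,n}\) in that neighborhood. Fix such an \(n\) and apply the proposition again, with the two domains exchanged. Both resulting domains are Jordan domains. If both indices are large, the domains contain the origin, and a fixed interior point of a hole of \(D_1\) lies in exactly one of them.
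\end{proof}

\section{Bounded conductors}\label{sec:body}

We now prove Theorem~\ref{th:main}. Put \(\nu=(k-1)/(k+1)\), and take the configurations of Theorem~\ref{th:match}. Near infinity, \(F_1=F_2=z-\nu c\) with \(c=O(1/z)\).

Let \(u_0\) be a harmonic function in \(\Omega\) with the prescribed current or voltage. It is nonconstant. Place the origin at a point where \(\nabla u_0\ne0\). On a small closed disk \(\Delta=\{|z|\le\rho\}\subset\Omega\), write \(u_0=u_0(0)+\re h_0\), with \(h_0\) univalent and \(h_0(0)=0\). Let \(A=\{\rho/2\le|z|\le\rho\}\), and let \(\mathcal B\) be a small closed ball about \(h_0\) in the disk algebra of \(\Delta\). There is \(\eta>0\) such that every \(h\in\mathcal B\) satisfies \(|h|\ge\eta\) on \(A\). By Rouch\'e's theorem, \(h\) takes each value of modulus less than \(\eta\) exactly once.

For small \(\epsilon>0\), put \(e_h=-\nu\epsilon\,c(h/\epsilon)\) on \(A\). In the uniform norm, both \(e_h\) and the Lipschitz constant of \(h\mapsto e_h\) are \(O(\epsilon^2)\). Split the Laurent series as \(e_h=e_h^++e_h^-\), where \(e_h^-\) contains the negative powers.

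If the current is prescribed, let \(v_h\) be the harmonic function in \(\Omega\) with \(v_h(0)=0\) such that \(\re e_h^-+v_h\) has zero normal derivative on \(\partial\Omega\). It exists because \(\re e_h^-\) has zero total flux. If the voltage is prescribed, require instead that this sum vanish on \(\partial\Omega\). On \(\Delta\), write \(v_h=\re R_h\), with \(R_h\) holomorphic and \(R_h(0)\) real.

The linear maps \(e_h\mapsto e_h^+\) and \(e_h\mapsto R_h\) are bounded in the uniform norm. For small \(\epsilon\), the map
\[
 h\longmapsto h_0+R_h-e_h^+
\]
is therefore a contraction of \(\mathcal B\). Its fixed point \(h\) satisfies
\begin{equation}\label{eq:glue}
 u_0+\re e_h^-+v_h=u_0(0)+\re\bigl(\epsilon F_j(h/\epsilon)\bigr)\quad\text{on }A,\qquad j=1,2 .
\end{equation}
Define \(u_j\) by the right side of \eqref{eq:glue} in \(\Delta\), and by the left side in the rest of \(\Omega\). By conformal invariance, \(u_j\) solves \eqref{eq:cond} for the inclusion \(h^{-1}(\epsilon D_j)\). These inclusions are distinct Jordan domains with analytic boundaries. The two solutions have the prescribed boundary data and agree outside \(\Delta\). This proves Theorem~\ref{th:main}.

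\section{Two results for volume potentials}\label{sec:potential}

Let \(d\geq2\), and write \(B_r\) for the ball of radius \(r\) about \(0\) in \(\R^d\). For a bounded density \(\mu\) of compact support, let \(U^\mu\) be its Newtonian potential, normalized by \(-\Delta U^\mu=\mu\). For \(d=2\) this is the logarithmic potential. Write \(U^E\) when \(\mu=\one_E\).

\subsection{The exterior inverse problem}

\begin{theorem}[Solid domains with equal potentials]\label{th:solid}
For every \(d\ge2\) there are distinct domains \(\Omega_1,\Omega_2\subset\R^d\), each the image of a ball under a homeomorphism of \(\R^d\), such that \(\Omega_1\cup\Omega_2\) is starlike and
\[
 U^{\Omega_1}=U^{\Omega_2}\quad\text{on }\R^d\setminus(\Omega_1\cup\Omega_2).
\]
\end{theorem}

We keep the geometry of Section~\ref{sec:slits} and replace Proposition~\ref{pr:move} by partial balayage \cite{GuS}. For \(\mu\in L^\infty(B_2)\), let \(u_\mu\) minimize \(\int(\frac12|\nabla u|^2+(1-\mu)u)\) among nonnegative \(u\in H^1_0(B_2)\). Put \(G(\mu)=\{u_\mu>0\}\). We use the following standard properties of this obstacle problem \cite[Chapters~II and~IV]{KSt}. The solution lies in \(W^{2,p}\) for all finite \(p\), satisfies \(\Delta u_\mu=(1-\mu)\one_{G(\mu)}\), and increases with \(\mu\). If uniformly bounded densities converge in \(L^1\), their solutions converge in \(C^1\). If \(G(\mu)\Subset B_2\) and \(\mu=0\) off \(G(\mu)\), then \(u_\mu\) has compact support, and so
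\begin{equation}\label{eq:bal}
 \Delta u_\mu=\one_{G(\mu)}-\mu,\qquad U^{G(\mu)}=U^\mu\quad\text{off }G(\mu).
\end{equation}
The next lemma uses Caffarelli's barrier argument for directional monotonicity \cite{Caf}.

\begin{lemma}\label{lem:star}
Let \(\mu_n\) be uniformly bounded densities that converge to \(\mu\) in \(L^1\) and vanish on an open set \(Y\subset B_2\). Suppose that \(u=u_\mu\) satisfies
\begin{equation}\label{eq:star}
 (x-y)\cdot\nabla u(x)\le0\quad\text{for all }|y|\le1/4
\end{equation}
at every \(x\in Y\). On each compact subset of \(Y\), the functions \(u_{\mu_n}\) satisfy \eqref{eq:star} for large \(n\). If \(u=0\) on \(Y\), they vanish on that subset for large \(n\).
\end{lemma}

\begin{proof}
Choose \(s>0\) so that the closed ball of radius \(s\) about each point \(x_0\) of the compact set lies in \(Y\). The function
\[
 (x-y)\cdot\nabla u_{\mu_n}(x)-|x-x_0|^2/d
\]
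is harmonic in the intersection of this ball with \(G(\mu_n)\). It is nonpositive off \(G(\mu_n)\), where the gradient vanishes. By \(C^1\) convergence it is nonpositive on the sphere for large \(n\), uniformly in \(x_0\) and \(y\). The maximum principle gives \eqref{eq:star} at \(x_0\). For the last assertion, apply the same argument to \(u_{\mu_n}-|x-x_0|^2/(2d)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:solid}]
\textit{The outer surfaces cross.}
For \(\mu_0=2^d\one_{B_{1/2}}\), the solution is \(U^{\mu_0}-U^{B_1}\). It is radially nonincreasing, and \(G(\mu_0)=B_1\). Fix a unit vector \(e\), and let \(K\subset B_{1/3}\) be a small closed ball about \(e/4\). Put
\[
 \mu_1=\mu_0+\one_K,\qquad \mu_2=\mu_0+\one_{-K},\qquad V_j=G(\mu_j).
\]
Then \(V_2=-V_1\) and \(V_j\supset B_1\). By Lemma~\ref{lem:star}, we can fix \(K\) so small that \(u_{\mu_j}\) satisfies \eqref{eq:star} for \(3/4\le|x|\le3/2\) and vanishes for \(|x|=3/2\). By subharmonicity it vanishes for \(|x|\ge3/2\).

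It follows that \(V_j\) is starlike about every point of \(B_{1/4}\). A bounded open set that is starlike about all points of a ball centered at \(0\) has a continuous radial function. Let \(\rho\) be that of \(V_1\). Integrating \eqref{eq:bal} against \(x\) gives \(\int_{V_1}x\,dx=|K|e/4\ne0\). Thus \(V_1\neq-V_1\), and there are a unit vector \(\theta\) and a number \(\ell\) with \(\rho(\theta)<\ell<\rho(-\theta)\).

\medskip
\noindent\textit{The slits become tubes.}
Choose a smooth path \(\gamma(r)\) in the unit sphere that equals \(e\) for \(r\le1/3\) and \(\theta\) for \(r\ge1/2\). Put
\[
 T_1=\{r\omega:1/4\le r\le\ell,\ |\omega|=1,\ |\omega-\gamma(r)|\le\tau\}\setminus K,
 \qquad P_1=K\cup T_1,
\]
and let \(T_2=-T_1\) and \(P_2=-P_1\). There is \(t\in(3/4,1)\) such that, for all small \(\tau\), the compact sets \(P_j\) are disjoint, \(P_1\subset tV_2\), and \(P_2\subset tV_1\). The end of \(T_j\) at radius \(\ell\) lies outside \(\overline{V_j}\). For a measurable set \(E\), define
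\[
 \mathcal G_1(E)=G(\mu_1-\one_{T_2\cap E}),\qquad
 \mathcal G_2(E)=G(\mu_2-\one_{T_1\cap E}).
\]
These sets decrease as \(E\) increases, and \(\mathcal G_j(E)\subset V_j\).

Fix \(t'\in(t,1)\). As \(\tau\to0\), the densities converge to \(\mu_j\) in \(L^1\), uniformly in \(E\). Hence we can fix \(\tau\) so small that all the corresponding solutions are positive on \(t'\overline{V_j}\). By Lemma~\ref{lem:star}, with \(Y=B_2\setminus t\overline{V_j}\), we may also assume that they satisfy \eqref{eq:star} outside \(t'V_j\). The set \(t'\overline{V_j}\) is starlike about every point of \(B_{1/8}\), so the same holds for each \(\mathcal G_j(E)\). Formula \eqref{eq:bal} applies to all these sets.

\medskip
\noindent\textit{Each surface compensates for the other tube.}
Put \(E_0=V_1\), \(E_n'=\mathcal G_2(E_n)\) and \(E_{n+1}=\mathcal G_1(E_n')\). The sets \(E_n\) decrease to a set \(E\), and the sets \(E_n'\) increase to a set \(E'\). The densities converge in \(L^1\), so the solutions converge in \(C^1\). Passing to the limit in the first equation of \eqref{eq:bal} gives \(E'=\mathcal G_2(E)\) and \(E=\mathcal G_1(E')\) up to null sets. Thus the open sets \(G_1=\mathcal G_1(E')\) and \(G_2=\mathcal G_2(E)\) satisfy \(G_1=\mathcal G_1(G_2)\) and \(G_2=\mathcal G_2(G_1)\).

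Let \(\Omega_j=G_j\setminus P_j\). By \eqref{eq:bal},
\[
 U^{\Omega_j}=U^{\mu_0}-U^{T_1\cap G_1}-U^{T_2\cap G_2}\quad\text{off }G_j,\qquad j=1,2 .
\]
Since \(P_1\subset\Omega_2\) and \(P_2\subset\Omega_1\), the domains are distinct, and their union is the starlike set \(G_1\cup G_2\). Their potentials agree outside this union.

Finally, a radial homeomorphism that fixes \(B_{1/2}\) carries \(G_1\) onto \(B_1\). Rotating each sphere \(|x|=r\) then moves \(\gamma(r)\) to \(e\). The image of \(\Omega_1\) is the unit ball with \(K\) and one straight channel from \(K\) to the boundary removed. This is a domain of revolution whose meridian section is a Jordan region meeting the axis in one segment. A homeomorphism of the meridian half-plane carries that section onto a half-disk, and hence carries the domain onto a ball. The same argument applies to \(\Omega_2\).
\end{proof}

\subsection{Moments of univalent polynomials}

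The image of \(\D\) under a univalent polynomial that fixes \(0\) is a quadrature domain with a single node. That is, the area integral of a holomorphic function over it is a fixed combination of finitely many derivatives at \(0\) \cite{AS}. The question whether such an identity determines a solid domain is studied in \cite{AHT}. The case \(\nu=0\) of Theorem~\ref{th:match} shows that it does not.

\begin{theorem}\label{th:poly}
There are distinct real polynomials \(p_1,p_2\) of the same degree, univalent on \(\overline\D\), with \(p_j(0)=0\) and \(p_j'(0)>0\), such that
\[
 \int_{p_1(\D)}z^m\,dA=\int_{p_2(\D)}z^m\,dA\qquad\text{for all }m\ge0 .
\]
\end{theorem}

\begin{proof}
Take \(\nu=0\) and follow the union \(V=\wh D_1\cup\wh D_2\) through the proof of Theorem~\ref{th:match}. At first it is bounded by a radial graph. At each point of \(\partial V\), every outer curve through that point is transversal to the ray and has its domain on the inner side.

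Proposition~\ref{pr:open} preserves these properties for large \(n\). Indeed, \(V=G\cup\wh D_2\), so the new union contains any given compact subset of \(V\) and lies in any given neighborhood of \(\overline V\). Near \(\partial V\), which misses \(\Sigma\), both new outer curves converge in \(C^1\), because \(\chi_n\) is the identity. The union of the final Jordan domains \(D_1,D_2\) is therefore starlike. By the Mayer--Vietoris sequence, their intersection is connected.

The two exterior functions together define a holomorphic function \(c\) near \(\C\setminus(D_1\cap D_2)\). By Runge's theorem, \(c\) is a uniform limit of polynomials in \(1/z\) on a smaller neighborhood. We may take them real and without constant term. Proposition~\ref{pr:move}, applied to both configurations, gives two distinct analytic Jordan domains containing \(0\) whose exterior function is one such polynomial \(R(1/z)\). Their moments agree, since these are the coefficients of the Cauchy transform at infinity.

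Let \(p_j\) map \(\D\) conformally onto these domains, with \(p_j(0)=0\) and \(p_j'(0)>0\). On \(\T\) we have \(\overline{p_j}=R(1/p_j)-Q_j\circ p_j\). The right side is meromorphic in \(\D\), and its only pole is at \(0\), of order \(\deg R\). By reflection, \(p_j\) is a polynomial of that degree. Symmetry makes its coefficients real.
\end{proof}

\section{Conclusion}

One measurement does not determine a simply connected inclusion in the plane, even when the boundary is analytic and the conductivity is known. In every dimension, two solid domains can have the same potential outside their union.

Both results rest on the same arrangement. The two outer boundaries cross, so the holes of each domain can be slit open along a set that lies entirely inside the other domain. Opening the slits makes only a small analytic change in the field outside that other domain, and its outer boundary can move to reproduce the change. In the plane, the comparison of harmonic primitives provides this motion for every contrast.

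The argument does not decide whether one measurement determines a convex inclusion, or whether finitely many measurements determine a general one. It also leaves the conductivity problem open in dimensions three and higher.

\section*{AI Declaration}

An AI system developed the proofs and wrote this article. The proofs have not been checked in a proof assistant.

\end{document}
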